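\documentclass[a4paper,twoside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{remark}[lem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\tv}{\tilde v}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\aav}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}

\begin{document}

\title{Leray Solutions as the Diffusion Limit of the Relativistic Boltzmann Equation with Large Data, from the Massless to the Newtonian Gas}
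\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove the incompressible Navier--Stokes--Fourier limit of the hard ball relativistic Boltzmann equation in $\R^3$, globally in time, for renormalized solutions with arbitrary initial fluctuations of finite entropy. The fluctuations need not be small, smooth or well prepared. The ratio of rest energy to temperature may depend on the Knudsen number in any way, so the massless gas, the Newtonian gas and all joint limits are included. The convergence is locally strong. If the initial fluctuations converge in entropy, the limiting velocity is a Leray--Hopf solution, even for ill-prepared data. If it also satisfies the energy equality, the convergence holds in $L^2(\R^3_x\times\R^3_v)$, uniformly in time, once an explicit initial layer is subtracted.
\end{abstract}

\tableofcontents

\section{Introduction}

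The Boltzmann equation of special relativity, which goes back to Lichnerowicz and Marrot \cite{LM40}, governs a dilute gas whose thermal speeds may be comparable with the speed of light. In the diffusive scaling it reads
\begin{equation}\label{rbe}
\partial_tF_\eps+\frac1\eps\tv\cdot\nabla_xF_\eps=\frac1{\eps^2}Q(F_\eps,F_\eps),\qquad (t,x,v)\in\R_+\times\R^3\times\R^3,
\end{equation}
where $\eps\in(0,1)$ is the Knudsen number and $v$ is the momentum. We choose units in which the thermal energy $k_0T$ is $1$ and the rest mass $m$ and the speed of light $\mathbf c$ satisfy $m+\mathbf c^{-2}=1$. The relativistic mass, the kinetic energy and the velocity of a particle are then
\[
\gamma=\sqrt{m^2+(1-m)|v|^2},\qquad E=\frac{|v|^2}{m+\gamma},\qquad \tv=\nabla_vE=\frac v\gamma .
\]
For hard balls the collision operator is
\begin{equation}\label{Q}
Q(F,F)=\int_{\R^3}\!\int_{\mathbb S^2}v_M\,(F'F'_*-FF_*)\,d\omega\,dv_*,\qquad
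v_M=\frac12\sqrt{|\tv-\tv_*|^2-(1-m)|\tv\times\tv_*|^2}.
\end{equation}
Stars and primes denote evaluation at $v_*,v',v'_*$. Collisions conserve $v+v_*$ and $E+E_*$, and $\omega$ is the outgoing direction in the centre-of-momentum frame; see \eqref{cm}.

One parameter $m\in[0,1]$ thus describes all regimes. The equation with unit mass, light speed $\mathbf c$ and temperature $T$ becomes \eqref{rbe} with $m=\mathbf c^2/(\mathbf c^2+k_0T)$ after dividing momenta by $(k_0T/m)^{1/2}$ and multiplying time by $(mk_0T)^{1/2}$. The value $m=1$ gives the Newtonian hard sphere gas, and $m=0$ gives the massless gas.

For fixed $\eps$, the linearized equation was analysed in \cite{DE88}, and solutions near equilibrium were constructed in \cite{GS93}. Estimates uniform for large $\mathbf c$ are given in \cite{COWX,WX}. The DiPerna--Lions theory \cite{DL} was carried over to relativistic data of finite mass in \cite{DE92,Jiang}. The massless equation has recently been studied in \cite{LNST,STV}. We refer to \cite{CK} for the physical background.

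For the Newtonian gas the Navier--Stokes limit is known in two settings. For strong solutions it is obtained by spectral methods \cite{BU,GT,CGT}, either for small data or as long as the fluid stays regular. For general data, Bardos, Golse and Levermore \cite{BGL} proposed to derive Leray's solutions from renormalized solutions. This program was completed by Golse and Saint-Raymond \cite{GSR04,GSR09}, and extended to soft potentials \cite{LeMa}, long-range interactions \cite{Ars} and bounded domains \cite{JM}.

For the relativistic gas, the Euler limit was justified by Hilbert expansions in \cite{SS,WX}. Li and Zhong \cite{LZ} recently studied the Navier--Stokes limit for small smooth fluctuations, with a convergence rate, a description of the initial layer, and constants independent of $\mathbf c\ge1$. To our knowledge, no relativistic counterpart of the Golse--Saint-Raymond theorem has been available for any value of $\mathbf c$. We prove one here, uniformly in $m\in[0,1]$, and we determine the initial layer in the same generality.

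Let $M=Z^{-1}e^{-E}$ be the Maxwell--J\"uttner distribution of unit mass, and write $\av\phi=\int\phi M\,dv$ and $G=F/M$. With $\Phi(r)=r\ln r-r+1$, the relative entropy and the entropy production are
\[
H(F)=\int_{\R^3}\av{\Phi(G)}\,dx,\qquad D(F)=\frac14\iiint v_M(F'F'_*-FF_*)\ln\frac{F'F'_*}{FF_*}\,d\omega\,dv_*\,dv .
\]
A \emph{renormalized solution} of \eqref{rbe} is a nonnegative $F\in C([0,\infty);L^1_{\rm loc}(\R^6))$ such that
\begin{equation}\label{ent}
H(F(t))+\frac1{\eps^2}\int_0^t\!\!\int D(F)\,dx\,ds\le H(F(0))<\infty\qquad\text{for all }t\ge0,
\end{equation}
and such that, for every $\beta\in C^1([0,\infty))$ with $(1+r)\beta'(r)$ bounded,
\begin{equation}\label{ren}
(\eps\partial_t+\tv\cdot\nabla_x)\beta(G)=\frac1{\eps M}\beta'(G)Q(F,F)
\end{equation}
in distributions, the right side being locally integrable. No conservation law is assumed. We measure the fluctuation by
\[
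f_\eps=\frac2\eps\big(\sqrt{F_\eps}-\sqrt M\big),\qquad\text{so that}\qquad F_\eps=M+\eps\sqrt Mf_\eps+\frac{\eps^2}4f_\eps^2 .
\]

The linearized collision operator on $L^2(Mdv)$ is
\[
L\phi=\iint v_MM_*(\phi'+\phi'_*-\phi-\phi_*)\,d\omega\,dv_* .
\]
Its null space is $N_0=\operatorname{span}\{1,v_1,v_2,v_3,E\}$. Let $P_0$ be the orthogonal projection onto $N_0$, and $P_1=I-P_0$. Through the isometry $\phi\mapsto\sqrt M\phi$, these operators also act on $L^2(dv)$. Put
\begin{gather*}
\bar E=\av E,\qquad c_v=\av{(E-\bar E)^2},\qquad c_p=c_v+1,\qquad h=\av{v_1^2}=m+(1-m)(\bar E+1),\\
\psi_0=E-\bar E-1,\qquad A=v\otimes\tv-\tfrac13(v\cdot\tv)I,\qquad B=\psi_0\tv .
\end{gather*}
The limit system is
\begin{equation}\label{NS}
\left\{\begin{aligned}
&h(\partial_tu+u\cdot\nabla_xu)+\nabla_xp=\kappa_1\Delta_xu,\qquad \dv u=0,\\
&c_p(\partial_t\theta+u\cdot\nabla_x\theta)=\kappa_0\Delta_x\theta,
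\end{aligned}\right.
\end{equation}
with viscosity $\kappa_1=-\av{A_{12}L^{-1}A_{12}}$ and heat conductivity $\kappa_0=-\av{B_1L^{-1}B_1}$. Given $f_0\in L^2(\R^6)$, the initial data are
\begin{equation}\label{NS0}
u(0)=\frac1h\,\mathbb P\!\int f_0\,v\sqrt M\,dv,\qquad\theta(0)=\frac1{c_p}\int f_0\,\psi_0\sqrt M\,dv,
\end{equation}
where $\mathbb P$ is the Leray projection. The sound speed is $c_s=(c_p/(hc_v))^{1/2}$, and the acoustic modes are
\[
\psi_\pm(\xi)=\sqrt{\frac{c_v}{2c_p}}\Big(1+\frac{E-\bar E}{c_v}\Big)\pm\frac1{\sqrt{2h}}\frac{v\cdot\xi}{|\xi|}.
\]
Their damping coefficient is $\kappa_2=-\av{A_\pm L^{-1}A_\pm}$, where $A_\pm=P_1(\psi_\pm\,\tv\cdot\xi/|\xi|)$. By isotropy it depends neither on $\xi$ nor on the sign. The oscillating part $f^{osc}_\eps$ of the solution is defined by its Fourier transform in $x$,
\begin{equation}\label{osc}
\hat f^{osc}_\eps(t,\xi)=\sum_\pm e^{\mp\ii c_s|\xi|t/\eps-\kappa_2|\xi|^2t}\Big(\int\hat f_0\,\psi_\pm\sqrt M\,dv\Big)\psi_\pm\sqrt M .
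\end{equation}
The coefficients $h,c_v,c_s,\kappa_0,\kappa_1,\kappa_2$ are positive continuous functions of $m\in[0,1]$ (Lemmas \ref{gap} and \ref{mom}).

\medskip
\noindent\textbf{Notations:} We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $\eps$ and $m$. The norm of $L^p(Mdv)$ is $\|\cdot\|_p$, and $\|\cdot\|=\|\cdot\|_2$. We set $w=1+|\tv|$ and $\|\phi\|_w^2=\av{w\phi^2}$. For functions of $(x,v)$ we put $(\phi,\zeta)=\int\av{\phi\zeta}\,dx$. The symbol $\tn\cdot$ denotes both the associated norm and the norm of $L^2(\R^6)$, which correspond under $\phi\mapsto\sqrt M\phi$.

\medskip
Our first result provides the solutions.

\begin{thm}\label{T1}
For every $m\in[0,1]$, every $\eps>0$ and every $F_0\ge0$ with $H(F_0)<\infty$, equation \eqref{rbe} has a renormalized solution with $F(0)=F_0$.
\end{thm}

We consider any sequence $\eps\to0$ and any renormalized solutions $F_\eps$, with parameters $m=m_\eps\in[0,1]$, such that
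\begin{equation}\label{hyp}
m_\eps\to m_0,\qquad\eps^{-2}H(F_\eps(0))\to H_0<\infty,\qquad f_\eps(0)\rightharpoonup f_0\ \text{ weakly in }L^2(\R^6).
\end{equation}
Every sequence with $H(F_\eps(0))\le C\eps^2$ satisfies \eqref{hyp} after extraction. The functions $f_\eps$ and $f_\eps^{osc}$ are formed with $m=m_\eps$. The system \eqref{NS}--\eqref{NS0}, the function $f$ below, and the terms $e^{sL}f_0$ and $e^{sL}P_1f_0$ are formed with $m=m_0$.

\begin{thm}\label{T2}
Assume \eqref{hyp}. There are a subsequence and a global weak solution
\[
(u,\theta)\in C([0,\infty);L^2_x\text{-weak})\cap L^2(0,\infty;\dot H^1_x)
\]
of \eqref{NS}--\eqref{NS0} with the following properties.

{\rm(1)} $f_\eps\to f:=(u\cdot v+\theta\psi_0)\sqrt M$ strongly in $L^2_{\rm loc}([0,\infty)\times\R^3_x;L^2(\R^3_v))$, and
\[
\frac1\eps\int(F_\eps-M)\,(1,v,E-\bar E)\,dv\to(-\theta,hu,c_v\theta)\quad\text{strongly in }L^1_{\rm loc}([0,\infty)\times\R^3).
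\]

{\rm(2)} For all $t\ge0$,
\begin{align}
\frac h2\|u(t)\|_{L^2_x}^2+\kappa_1\int_0^t\|\nabla u\|_{L^2_x}^2\,ds&\le\frac h2\|u(0)\|_{L^2_x}^2+\Big(H_0-\frac12\tn{f_0}^2\Big),\label{eu}\\
\frac{c_p}2\|\theta(t)\|_{L^2_x}^2+\kappa_0\int_0^t\|\nabla\theta\|_{L^2_x}^2\,ds&=\frac{c_p}2\|\theta(0)\|_{L^2_x}^2.\label{et}
\end{align}
In particular, $u$ is a Leray--Hopf solution if $H_0=\frac12\tn{f_0}^2$.
\end{thm}

\begin{thm}\label{T3}
Assume \eqref{hyp} with $H_0=\frac12\tn{f_0}^2$, and let $0<T\le\infty$. If equality holds in \eqref{eu} for all finite $t\le T$, then along the subsequence of Theorem \ref{T2}
\begin{equation}\label{layer}
\sup_{0\le t<T}\tn{f_\eps(t)-f(t)-f^{osc}_\eps(t)-e^{tL/\eps^2}P_1f_0}\longrightarrow0 .
\end{equation}
The equality holds, and \eqref{layer} is valid for the whole sequence, if the first equation of \eqref{NS} with datum $u(0)$ has a Leray--Hopf solution belonging to $L^r(0,T';L^s_x)$ for all finite $T'\le T$, where $2/r+3/s=1$ and $s>3$.
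\end{thm}

\begin{remark}\rm
The condition $H_0=\frac12\tn{f_0}^2$ does not restrict $f_0$. Since $\Phi(1+r)\le r^2$, dominated convergence shows that it holds for $F_\eps(0)=M+\eps\sqrt Mf_0$ whenever this function is nonnegative. For arbitrary $f_0\in L^2(\R^6)$ it holds for
\[
F_\eps(0)=M+\eps\sqrt Mf_0\,\one_{\{|f_0|\le\eps^{-1/2}\sqrt M\}} .
\]
Thus every finite-energy datum for \eqref{NS} is reached. The layer in \eqref{layer} has the two components found in \cite{LZ} for small smooth data. Unlike \cite{LZ}, we work in $L^2$ and give no rate.
\end{remark}

\begin{remark}\rm
For $m\equiv1$, weak convergence to a solution of \eqref{NS} is the theorem of \cite{GSR09}. The energy inequality obtained there has the whole entropy $H_0$ on its right side, so it gives Leray's inequality only for well-prepared data. Inequality \eqref{eu} shows that the acoustic and microscopic parts of $f_0$ never feed the incompressible flow. To our knowledge, \eqref{eu} and Theorem \ref{T3} are new for renormalized solutions even when $m\equiv1$.
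\end{remark}

\begin{remark}\rm
One has $(h,c_p,c_s^2)=(1,\frac52,\frac53)$ at $m=1$, and $(h,c_p,c_s^2)=(4,4,\frac13)$ at $m=0$. Our constants differ from the closed formulas for $a$ and $b$ in \cite{LZ}. Those give a sound speed of order $\mathbf c^2$, whereas an eigenvalue of $P_0\tv_1P_0$ cannot exceed $\mathbf c$. No result of \cite{LZ} is used below.
\end{remark}

We now describe the proof. The entropy framework is that of \cite{BGL}. From \cite{GSR09} we take the square-root fluctuation, the use of the spectral gap to measure relaxation, and the splitting of the fluxes. Three further ingredients are needed.

The first is a spectral gap that is uniform on $0\le m\le1$. It follows from the norm continuity in $m$ of the compact part of $L$. The key fact is that the outgoing energy in a collision is uniformly distributed on an interval containing both incoming energies.

The second excludes concentration of $f_\eps^2$. The mixing argument of \cite{GSR02} uses the absolute continuity of the law of $\tv$, which is lost as $m\to0$ because $\tv$ concentrates on a sphere. We derive a linear inequality for the macroscopic density $\int f_\eps^2\,dv$ and iterate it. The sum of two independent isotropic displacements has a density, uniformly in $m$. This double iteration is similar in spirit to the one in \cite{Guo}.

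The third is an exact account of the initial entropy. We test both the entropy and its production against the fluid solution, the damped sound waves and the relaxation layer. Related correctors were used for the incompressible Euler limit in \cite{SR09}, and for the linear equation in \cite{BGS}.

Section \ref{s2} treats the linearized operator. Section \ref{s3} derives approximate fluid equations for renormalized solutions. The three theorems are proved in Section \ref{s4}. The appendix contains the moment identities and the estimates of the collision kernel.

\section{Spectral analysis}\label{s2}

Let $d\mu=v_MMM_*\,d\omega\,dv_*\,dv$ and $\aav X=\int X\,d\mu$. By \eqref{inv}, $\mu$ is invariant under the exchanges $v\leftrightarrow v_*$, $v'\leftrightarrow v'_*$ and $(v,v_*)\leftrightarrow(v',v'_*)$. Put $[\phi]=\phi'+\phi'_*-\phi-\phi_*$ and $\nu=\iint v_MM_*\,d\omega\,dv_*$. By Lemma \ref{nu}, $\nu$ is comparable with $w$. The form of $-L$, defined on $L^2(wMdv)$, is
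\begin{equation}\label{form}
\cD(\phi,\zeta)=\tfrac14\aav{[\phi][\zeta]}=-\aav{\zeta[\phi]}=\av{\nu\phi\zeta}+\aav{\zeta\phi_*}-2\aav{\zeta\phi'}.
\end{equation}
Hence there is a bounded self-adjoint operator $K_m$ on $L^2(dv)$ such that
\[
\cD(\phi,\zeta)=\int(I-K_m)(\sqrt{\nu M}\phi)\,\sqrt{\nu M}\zeta\,dv .
\]
The next lemma is proved in Section \ref{s52}.

\begin{lem}\label{comp}
The operator $K_m$ is compact, and $m\mapsto K_m$ is continuous on $[0,1]$ in operator norm.
\end{lem}

The following fact is classical for $m>0$. We give a proof that includes $m=0$.

\begin{lem}\label{null}
If $\cD(\phi,\phi)=0$, then $\phi\in N_0$.
\end{lem}
\begin{proof}
Average the identity $[\phi]=0$ in $\omega$. By \eqref{cm}, $\phi+\phi_*$ is almost everywhere a function of $v+v_*$ and $E+E_*$. These quantities are preserved by the flows of the vector fields $(\tv-\tv_*)\times(\nabla_v-\nabla_{v_*})$. Therefore
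\[
(\tv-\tv_*)\times\big(\nabla\phi(v)-\nabla\phi(v_*)\big)=0\quad\text{in distributions on }(\R^3\setminus0)^2 .
\]
Test in $v_*$ against $\zeta\in C_c^\infty(\R^3\setminus0)$ with $\int\zeta\,dv=0$ and $\int\tv\zeta\,dv=n$. Any $n\in\R^3$ can be obtained in this way. We find that $n\times\nabla\phi$ is an affine function of $\tv$. So $\nabla\phi=n_0+J\tv$ for a constant vector $n_0$ and a constant matrix $J$. Taking $v_*=-v$ gives $\tv\times J\tv=0$ for all $v$, so $J$ is scalar. Since $\tv=\nabla E$, the lemma follows.
\end{proof}

\begin{lem}\label{gap}
{\rm(1)} For all $m\in[0,1]$, $\|P_1\phi\|_w^2\lesssim\cD(\phi,\phi)$.

{\rm(2)} Suppose that $P_0X=0$ and that $\sqrt MX\in L^2(dv)$ depends continuously on $m$. Let $\check X=(-L)^{-1}X$, so that $P_0\check X=0$ and $\cD(\check X,\phi)=\av{X\phi}$ for all $\phi$. Then $\sqrt{wM}\check X\in L^2(dv)$ depends continuously on $m$. In particular, $\kappa_0,\kappa_1,\kappa_2$ are positive and continuous on $[0,1]$.
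\end{lem}
\begin{proof}
By Lemma \ref{null}, the kernel of $I-K_m\ge0$ is $\sqrt{\nu M}N_0$. The orthogonal projection $R_m$ onto it is norm continuous in $m$. By Lemma \ref{comp}, $I-K_m+R_m$ is invertible for every $m$. Its inverse is norm continuous, hence bounded on $[0,1]$. This gives
\[
\inf_{\psi\in N_0}\|\phi-\psi\|_w^2\lesssim\cD(\phi,\phi).
\]
Part (1) follows because $P_1$ is uniformly bounded on $L^2(wMdv)$. Part (2) follows from the formula
\[
\check X=P_1\Big((\nu M)^{-1/2}(I-K_m+R_m)^{-1}\big(\sqrt{M/\nu}\,X\big)\Big).
\]
The coefficients are positive because $A_{12}$, $B_1$ and $A_\pm$ are nonzero.
\end{proof}

For a field $y(x)$ with values in $N_0$, define
\[
\bA y=P_0(\tv\cdot\nabla_xy),\qquad\check y=(-L)^{-1}P_1(\tv\cdot\nabla_xy),\qquad\bB y=-P_0(\tv\cdot\nabla_x\check y).
\]
Then $\bA$ is skew-adjoint, $\bB$ is symmetric, and $(\bB y,y)=\int\cD(\check y,\check y)\,dx$. For $y=\rho+u\cdot v+\theta(E-\bar E)$, Lemma \ref{mom} gives
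\[
\bA y=\dv u+h^{-1}v\cdot\nabla(\rho+\theta)+c_v^{-1}(E-\bar E)\dv u .
\]
The symbol $\bA(\xi)$ therefore has the simple eigenvalues $\pm\ii c_s|\xi|$, with unit eigenvectors $\psi_\pm$, and the triple eigenvalue $0$. The kernel of $\bA$ consists of the fields $u\cdot v+\theta\psi_0$ with $\dv u=0$. Let $P_s$ be the orthogonal projection onto this kernel, and let $P_a=P_0-P_s$. With this notation, \eqref{NS0} says that $f(0)=P_sf_0$, and
\[
f^{osc}_\eps(t)=e^{-t\bA/\eps+\kappa_2t\Delta}P_af_0 .
\]

\begin{lem}\label{wave}
Let $y_0=P_ay_0$. Suppose that $\hat y_0$ is supported in a fixed compact subset of $\R^3\setminus0$ and that its derivatives are bounded uniformly in $m$. Let $y$ solve
\[
\partial_ty+\eps^{-1}\bA y+\bB y=0,\qquad y(0)=y_0 .
\]
Then, for $t\le T<\infty$ and every $k$,
\begin{gather*}
\|y\|_{H^k_x}+\eps\|\partial_ty\|_{H^k_x}\lesssim1,\qquad\|y-e^{-t\bA/\eps+\kappa_2t\Delta}y_0\|_{H^k_x}\lesssim\eps,\\
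\|\nabla_xy\|_{L^\infty_x}\lesssim\eps+(1+t/\eps)^{-1}.
\end{gather*}
\end{lem}
\begin{proof}
The matrix $\eps^{-1}\bA(\xi)+\bB(\xi)$ generates a contraction semigroup, which gives the first bound. On the support of $\hat y_0$, perturbation of simple eigenvalues shows that $\bA(\xi)+\eps\bB(\xi)$ has the eigenvalues $\pm\ii c_s|\xi|+\eps\kappa_2|\xi|^2+O(\eps^2)$, with eigenvectors $\psi_\pm+O(\eps)$. This gives the second bound. The third follows from the second and the dispersive estimate for the wave equation in $\R^3$.
\end{proof}

\section{Fluid approximation of renormalized solutions}\label{s3}

In this section we assume \eqref{hyp} and usually omit the index $\eps$. We fix $T<\infty$, and constants may depend on $T$. The symbol $L^p$ stands for $L^p((0,T)\times\R^3)$. We use the spaces
\[
\cX=L^1+L^2,\qquad\cY=L^2+L^4 .
\]
Note that $\cY\cdot\cY\subset\cX\subset L^1(0,T;H^{-2})$, and that $X^2\to0$ in $\cX$ implies $X\to0$ in $\cY$.

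\subsection{Relaxation to local equilibrium}

Define
\[
\phi=\frac2\eps(\sqrt G-1),\qquad q=\frac2{\eps^2}\big(\sqrt{G'G'_*}-\sqrt{GG_*}\big),\qquad\phi^0=P_0\phi,\qquad\phi^1=P_1\phi .
\]
We also use the following functions of $(t,x)$:
\[
a=\|\phi\|,\qquad b=\|\phi\|_w,\qquad d=\aav{q^2}^{1/2},\qquad\eta=\eps^{-2}\av{\Phi(G)},\qquad\alpha=\min(1,\eps a).
\]
Since $\Phi(r)\ge(\sqrt r-1)^2$ and $(r-s)\ln(r/s)\ge4(\sqrt r-\sqrt s)^2$, inequality \eqref{ent} gives
\begin{equation}\label{ap}
a^2\le4\eta,\qquad\int\eta(t)\,dx\le\cH_\eps(t):=\frac{H(F_\eps(0))}{\eps^2}-\frac14\int_0^t\!\!\int d^2\,dx\,ds\lesssim1 .
\end{equation}
In particular $d$ is bounded in $L^2((0,\infty)\times\R^3)$. Write $S=\eps\partial_t+\tv\cdot\nabla_x$. The definition of $q$ and equation \eqref{ren} give
\begin{gather}
\eps q=[\phi]+\frac\eps2(\phi'\phi'_*-\phi\phi_*),\label{qid}\\
S\beta(G)=\beta'(G)\iint v_MM_*\Big(\eps q\sqrt{GG_*}+\frac{\eps^3}4q^2\Big)\,d\omega\,dv_*.\label{Sb}
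\end{gather}
We will also use Young's inequality in the form
\begin{equation}\label{young}
EG\le2\Phi(G)+2e^{E/2}.
\end{equation}

\begin{lem}\label{relax}
Let $\phi^\flat=\min(|\phi|,1/\eps)$ and $\phi^\sharp=\min(|\phi^1|,1/\eps)$. For almost every $(t,x)$,
\[
\|\phi^1\|_w^2\lesssim\eps^2d^2+\alpha a\sqrt\eta,\qquad b^2\lesssim\eta+\eps^2d^2,\qquad\|\phi^\sharp\|_4^2+\|\phi^\flat\|_4^2\lesssim d+a^2 .
\]
\end{lem}
\begin{proof}
We have $\eps^2\phi^2\le4(G+1)$, and $w^2\lesssim1+E$ by Lemma \ref{mom}. So \eqref{young} gives
\begin{equation}\label{bad}
\eps^2b^2\lesssim\av{G+1}^{1/2}\av{w^2(G+1)}^{1/2}\lesssim(1+\eps a)(1+\eps\sqrt\eta).
\end{equation}
In particular $b$ is finite almost everywhere. Since $v_M\le w+w_*$, we have $\aav{\phi^2\phi_*^2}\lesssim a^2b^2$. Hence \eqref{qid} and Lemma \ref{gap} give
\[
\|\phi^1\|_w\le C_1\eps(d+ab),\qquad b\le\|\phi^1\|_w+Ca .
\]
We may assume $C_1\ge1$. If $\eps a\le1/(2C_1)$, we absorb $b$ and obtain $\|\phi^1\|_w\lesssim\eps(d+a^2)$. Together with $\|\phi^\sharp\|_4^2\le\|\phi^1\|/\eps$, this gives the bounds on $\phi^1$ and $\phi^\sharp$.

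If $\eps a>1/(2C_1)$, then $\alpha\gtrsim1$, and \eqref{bad} gives $\|\phi^1\|_w^2\lesssim b^2\lesssim a\sqrt\eta$. Moreover $\|\phi^\sharp\|_4^2\le\eps^{-2}\lesssim a^2$.

The remaining bounds follow from $b\lesssim a+\|\phi^1\|_w$ and $\phi^\flat\le|\phi^0|+\phi^\sharp$.
\end{proof}

\subsection{Absence of concentration}

\begin{lem}\label{mix}
We have
\[
\lim_{\lambda\to\infty}\sup_\eps\int_0^T\!\!\int_{\{a>\lambda\}}a^2\,dx\,dt=0 .
\]
\end{lem}
\begin{proof}
Let $\chi(t,x)$ take values in $[0,1]$ and vanish for $t\notin[0,T]$. Put
\[
\cA_\tau\chi(t,x)=\av{\chi(t-\eps\tau,x-\tau\tv)} .
\]
We claim that for each $\delta>0$ there are $\tau\in(0,1]$ and $K\ge1$, independent of $\eps$ and $\chi$, such that
\begin{equation}\label{step}
\iint\chi a^2\le\delta+K\iint(\cA_\tau\chi)\,a^2+K\Big(\iint\chi\Big)^{1/2}.
\end{equation}

Fix a smooth $\sigma:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\Lambda\ge e^2$, let
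\[
\beta_\Lambda(r)=\frac{(r-1)^2}{r+1}\,\sigma(r/\Lambda),\qquad Y=\eps^{-2}\beta_\Lambda(G).
\]
On $\{G\le\Lambda\}$ we have $\phi^2\le4Y$. On $\{G>\Lambda\}$ we have $\eps^2\phi^2\le4G\le8\Phi(G)/\ln\Lambda$. Also $Y\le C_\Lambda(\phi^\flat)^2$. Thus, by Lemma \ref{relax},
\begin{equation}\label{Yb}
a^2\le4\av Y+\frac{8\eta}{\ln\Lambda},\qquad\|Y\|\le C_\Lambda(d+a^2).
\end{equation}
Next, $|\beta_\Lambda'(G)|(1+\sqrt G)\le C_\Lambda\eps\phi^\flat$ and $\eps\phi^\flat\le1$. So \eqref{Sb} gives
\[
\av{|SY|}\le C_\Lambda\big(\aav{(|\phi|+|\phi_*|)|q|}+\eps d^2\big)\le C_\Lambda(bd+\eps d^2).
\]
The right side is bounded in $L^1((0,T+1)\times\R^3)$. We integrate along characteristics, change variables, and apply the Cauchy--Schwarz inequality in $v$:
\begin{align*}
\iint\chi\av Y&\le\iint\av{\chi(t-\eps\tau,x-\tau\tv)\,Y}+C_\Lambda\tau\\
&\le C_\Lambda\iint(\cA_\tau\chi)^{1/2}(d+a^2)+C_\Lambda\tau .
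\end{align*}
Since $\iint\cA_\tau\chi=\iint\chi$, the term containing $d$ is at most $C_\Lambda(\iint\chi)^{1/2}$. In the other term we use $(\cA_\tau\chi)^{1/2}\le\tau+\tau^{-1}\cA_\tau\chi$. Choosing first $\Lambda$ large and then $\tau$ small proves \eqref{step}.

Now apply \eqref{step} to $\cA_\tau\chi$, with $T+1$ and $\delta/K$ in place of $T$ and $\delta$. We obtain $\tau'$ and $K'$ such that
\begin{equation}\label{two}
\iint\chi a^2\le2\delta+K'\sup_{t,x}(\cA_{\tau'}\cA_\tau\chi)+K'\Big(\iint\chi\Big)^{1/2}.
\end{equation}
The sum of two independent vectors, uniformly distributed on spheres of radii $r$ and $r'$, has density at most $(8\pi rr'|y|)^{-1}$ at the point $y$. The law of $\tv$ is isotropic, and $\av{|\tv|^{-1}}\lesssim1$. Hence
\[
\cA_{\tau'}\cA_\tau\chi(t,x)\lesssim\frac1{\tau\tau'}\int\frac{\chi(t-\eps\tau-\eps\tau',x-y)}{|y|}\,dy\lesssim\frac1{\tau\tau'}\sup_s\Big(\int\chi(s,y)\,dy\Big)^{2/3}.
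\]
Take $\chi=\one_{\{a>\lambda,\ 0\le t\le T\}}$. By \eqref{ap}, $\int\chi(s,y)\,dy\lesssim\lambda^{-2}$ for all $s$. Let $\lambda\to\infty$ in \eqref{two}, and then let $\delta\to0$.
\end{proof}

Call a function $\Gamma:[-2,\infty)\to\R$ a \emph{truncation} if it is bounded and Lipschitz and $|\Gamma(s)-s|\lesssim s^2$. For such $\Gamma$, write $\phi^\Gamma=\Gamma(\eps\phi)/\eps$.

\begin{lem}\label{trunc}
Both $\|\phi^1\|_w$ and $\alpha^{1/2}b$ tend to $0$ in $L^2$. For every truncation $\Gamma$,
\[
\|\phi^\Gamma-\phi^0\|\to0\ \text{ in }L^2,\qquad\|(1+E)^2(\phi^\Gamma-\phi^0)\|\to0\ \text{ in }\cY .
\]
\end{lem}
\begin{proof}
Since $\alpha\le\eps\lambda+\one_{\{a>\lambda\}}$, Lemma \ref{mix} gives $\alpha a^2\to0$ in $L^1$. The first assertion then follows from Lemma \ref{relax} and the Cauchy--Schwarz inequality.

Extend $\Gamma$ by a constant to $s<-2$, and compare both $\phi^\Gamma$ and $\phi^0$ with $\Gamma(\eps\phi^0)/\eps$. This gives
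\[
|\phi^\Gamma-\phi^0|\lesssim\phi^\sharp+\min(|\phi^0|,\eps|\phi^0|^2)\lesssim\phi^\sharp+\alpha a(1+E)^2 .
\]
It remains to note that $\|\phi^\sharp\|\le\|\phi^1\|$, and that
\[
\|(1+E)^2\phi^\sharp\|^2\lesssim\|\phi^\sharp\|\,\|\phi^\sharp\|_4\lesssim\|\phi^1\|\,(d+a^2)^{1/2}\to0\quad\text{in }\cX .\qedhere
\]
\end{proof}

\subsection{Approximate conservation laws}

Fix a smooth $\beta$ such that $\beta(r)=r-1$ on $[0,2]$ and $\beta$ is constant for large $r$. The functions
\[
\Gamma_0(s)=\beta\big((1+\tfrac s2)^2\big),\qquad\Gamma_1(s)=(2+s)\,\beta'\big((1+\tfrac s2)^2\big)-2,\qquad\Gamma_2(s)=\frac{4(\Gamma_0(s)-s)}s
\]
are truncations. They satisfy
\begin{equation}\label{Gam}
\frac{\beta(G)}\eps=\phi^{\Gamma_0}=\phi+\frac\eps4\phi\,\phi^{\Gamma_2},\qquad
\beta'(G)\sqrt{GG_*}=\Big(1+\frac\eps2\phi^{\Gamma_1}\Big)\Big(1+\frac\eps2\phi_*\Big).
\end{equation}
Let $\one_\eps$ be the indicator function of $\{E\le\eps^{-1/2}\}$. We work with the renormalized fluctuation
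\[
z=\one_\eps\,\beta(G)/\eps .
\]
For every $k$, $\|(1+E)^k(1-\one_\eps)\|\lesssim\eps^2$. Therefore
\begin{equation}\label{z}
|z|\lesssim|\phi|,\qquad\|z-\phi^0\|\to0\ \text{ in }L^2,\qquad\av{(1+E)|z-\phi|}\lesssim\eps^{1/2}a^2+\eps a .
\end{equation}
By \eqref{Gam}, $|\beta'(G)\sqrt{GG_*}-1|\lesssim\eps(|\phi|+|\phi_*|)$. So \eqref{Sb} gives
\begin{equation}\label{Sz}
\av{|Sz|}\lesssim d+\eps bd+\eps^2d^2,\qquad\av{\zeta Sz}=\aav{\zeta q}+O(\eps bd+\eps^2d^2).
\end{equation}
The second relation holds, once $\eps$ is small, for any fixed bounded $\zeta$ with compact support in $v$.

\begin{lem}\label{cons}
Let $\psi\in\{1,v_1,v_2,v_3,E\}$ and $X=P_1(\tv_k\psi)$, $k=1,2,3$.

{\rm(1)} $\partial_t\av{\psi z}+\eps^{-1}\dv\av{\psi\tv z}\to0$ in $\cX$.

{\rm(2)} $\eps^{-1}\av{Xz}-\frac12\av{X(\phi^0)^2}+\aav{\check Xq}\to0$ in $\cX$.

{\rm(3)} Let $Y=Y_\eps(t,x)$ be bounded in $L^\infty(0,T;H^2)$, with $\eps\partial_tY$ bounded in $L^\infty(0,T;L^2_x)$. Then, uniformly for $t\le T$,
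\[
\int_0^t\!\!\int\big(Y\aav{\check Xq}+\nabla Y\cdot\av{\check X\tv\phi^0}\big)\,dx\,ds\to0 .
\]
\end{lem}
\begin{proof}
(1) By \eqref{Sb} and \eqref{Gam}, the left side equals
\[
\aav{\one_\eps\psi Wq}+\aav{\one_\eps\psi Rq}+O(\eps^{1/2}d^2),
\]
where
\[
W=\frac1\eps+\frac12(\phi^0+\phi^0_*),\qquad R=\frac12(\phi^{\Gamma_1}-\phi^0)+\frac12\phi^1_*+\frac\eps4\phi^{\Gamma_1}\phi_* .
\]
The function $W$ is invariant under the symmetries of $\mu$. Hence $\aav{\psi Wq}=-\frac14\aav{[\psi]Wq}=0$, and
\[
|\aav{\one_\eps\psi Wq}|=|\aav{(1-\one_\eps)\psi Wq}|\lesssim\eps(1+a)d .
\]
Next, $\|\eps\phi^{\Gamma_1}\|_4\lesssim\alpha^{1/2}$, because $\eps\phi^{\Gamma_1}$ is bounded and has norm $O(\alpha)$ in $L^2(Mdv)$. Using $v_M\le ww_*$, we obtain
\[
|\aav{\one_\eps\psi Rq}|\lesssim d\,\Big(\|(1+E)^2(\phi^{\Gamma_1}-\phi^0)\|+\|\phi^1\|_w+\alpha^{1/2}b\Big).
\]
All these terms tend to $0$ in $\cX$, by \eqref{ap} and Lemma \ref{trunc}.

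(2) We have $|X|\lesssim(1+E)^2$. By \eqref{Gam},
\[
\eps^{-1}\av{Xz}=\eps^{-1}\av{X\phi}+\tfrac14\av{X\phi\,\phi^{\Gamma_2}}+O(\eps a).
\]
By Lemma \ref{trunc}, the middle term differs from $\frac14\av{X(\phi^0)^2}$ by $o(1)$ in $\cX$. By \eqref{form} and \eqref{qid},
\[
\eps^{-1}\av{X\phi}=\frac1{4\eps}\aav{[\check X][\phi]}=-\aav{\check Xq}-\frac18\aav{[\check X](\phi'\phi'_*-\phi\phi_*)} .
\]
Replacing $\phi$ by $\phi^0$ in the last term costs $O(b\|\phi^1\|_w)$, which tends to $0$ in $L^1$. Squaring the identity $(\phi^0)'+(\phi^0)'_*=\phi^0+\phi^0_*$ gives
\[
(\phi^0)'(\phi^0)'_*-\phi^0\phi^0_*=-\tfrac12[(\phi^0)^2].
\]
So the last term becomes $\frac14\cD(\check X,(\phi^0)^2)=\frac14\av{X(\phi^0)^2}$. This proves (2).

(3) Let $\delta>0$. By Lemma \ref{gap}, there is a fixed $\zeta\in C_c(\R^3)$ with $\|\check X-\zeta\|_w\le\delta$ for small $\eps$. Multiply the second relation of \eqref{Sz} by $Y$ and integrate by parts. With \eqref{z}, this gives
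\[
\int_0^t\!\!\int\big(Y\aav{\zeta q}+\nabla Y\cdot\av{\zeta\tv\phi^0}+\eps\partial_tY\av{\zeta\phi^0}\big)\,dx\,ds\to0 .
\]
Since $P_0\check X=0$, we have $|\av{\zeta\phi^0}|\le\delta a$. Replacing $\zeta$ by $\check X$ in the other two terms costs $O(\delta)$. Let $\delta\to0$.
\end{proof}

We restate the lemma in the form in which it will be used. Let $y=y_\eps(t,x)$ be an $N_0$-valued field such that $y$ and $\eps\partial_ty$ are bounded in $L^\infty(0,T;H^3)$. Then, uniformly for $t\le T$,
\begin{align}
(y,z)\Big|_0^t&=\int_0^t(\partial_ty+\eps^{-1}\bA y,z)\,ds\notag\\
&\quad+\int_0^t\!\!\int\Big(\frac12\av{(\phi^0)^2P_1(\tv\cdot\nabla y)}-\aav{\check yq}\Big)\,dx\,ds+o(1),\label{weak1}\\
\int_0^t\!\!\int\aav{\check yq}\,dx\,ds&=\int_0^t(\bB y,\phi^0)\,ds+o(1).\label{weak2}
\end{align}

The last lemma of this section is a velocity averaging statement in the spirit of \cite{GLPS}. Let $\Pi_N$ be the Fourier multiplier in $x$ with symbol $\sigma(|\xi|/N)$.

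\begin{lem}\label{xcomp}
For every compact $\mathcal K\subset[0,\infty)\times\R^3$,
\[
\lim_{N\to\infty}\limsup_{\eps\to0}\int_{\mathcal K}\|(1-\Pi_N)\phi^0\|^2\,dx\,dt=0 .
\]
\end{lem}
\begin{proof}
Let $\chi\in C_c^\infty((0,\infty)\times\R^3)$ and $\Xi=\chi\phi^0$. The commutator $[\chi,\Pi_N]$ has norm $O(1/N)$ on $L^2_x$, and $\phi^0$ is bounded in $L^\infty_tL^2_x$. It therefore suffices to bound the high frequencies of $\Xi$.

Put $\Xi_s=\Xi(t+\eps s,x+s\tv,v)$. By \eqref{z} and \eqref{Sz}, applied to $\chi z$,
\[
\iint\av{|\Xi_s-\Xi|}\le Cs+o(1),
\]
where $o(1)$ does not depend on $s$. Since $|\Xi|\lesssim a(1+E)$, Lemma \ref{mix} shows that $\Xi^2$ is uniformly integrable. The same is true of $\Xi_s^2$, which has the same distribution. Hence
\begin{equation}\label{trans}
\lim_{s_0\to0}\limsup_{\eps\to0}\sup_{0\le s\le s_0}\iint\av{|\Xi_s-\Xi|^2}=0 .
\end{equation}

Take the Fourier transform in $(t,x)$, with dual variables $(\tau,\xi)$. The average of $|e^{\ii s(\eps\tau+\tv\cdot\xi)}-1|^2$ over $s\in(0,s_0)$ is at least $1$ outside the set
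\[
V=\{v:\ |\eps\tau+\tv\cdot\xi|<2/s_0\}.
\]
By isotropy, $\av{\one_V}\lesssim\av{|\tv|^{-1}}/(s_0|\xi|)$. Since $\hat\Xi(\tau,\xi)$ lies in the complexification of $N_0$,
\[
\av{\one_V|\hat\Xi|^2}\lesssim\av{\one_V}^{1/2}\|\hat\Xi\|^2 .
\]
The left side is thus at most $\frac12\|\hat\Xi\|^2$ when $|\xi|\ge C_2/s_0$, for a suitable constant $C_2$. By Plancherel's theorem, $\iint_{|\xi|\ge C_2/s_0}\|\hat\Xi\|^2$ is at most twice the supremum in \eqref{trans}.
\end{proof}

\section{Diffusion limit and initial layer}\label{s4}

\subsection{Global existence}

The results of \cite{DE92,Jiang} concern data of finite mass, so we include a proof. It follows the method of DiPerna and Lions \cite{DL,Lions}.

\begin{proof}[Proof of Theorem \ref{T1}]
For $m=1$ the theorem is due to Lions \cite{Lions}; it is stated in this form in \cite[Theorem 2.2]{GSR09}. Let $m<1$, so that $\tv$ and $v_M$ are bounded. By scaling, we may take $\eps=1$.

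\emph{Step 1: approximation.} Let $Q^\pm(G)$ be the gain and loss parts of $Q(MG,MG)/M$, and write $Q^-(G)=G\,\nu(G)$. Define $Q_n^\pm$ and $\nu_n$ by inserting in the collision integrals the factor
\[
\chi_n=\big(1+(G+G_*+G'+G'_*)/n\big)^{-1}.
\]
The function $\chi_n(G'G'_*-GG_*)$ is globally Lipschitz on $[0,\infty)^4$. So $Q_n=Q_n^+-Q_n^-$ is Lipschitz on nonnegative functions, both in $L^\infty$ and in $L^2(Mdvdx)$. Moreover $Q_n(1)=0$ and $Q_n(G)\ge-CnG$.

Take as initial datum $\min(\max(F_0/M,1/n),n)$ for $|x|\le n$, and $1$ elsewhere. Its relative entropy is at most $H(F_0)$. Picard iteration for $SG=Q_n(\max(G,0))$ gives a global solution $G_n$. On bounded time intervals, $G_n-1$ is bounded in $L^2\cap L^\infty$ and $G_n\ge e^{-Cnt}/n$. We may therefore multiply the equation by $\ln G_n$. This gives \eqref{ent}, with $D$ replaced by $\frac14\av{D_n}$, where
\[
D_n=\iint v_MM_*\,\chi_n\,(G_n'G'_{n*}-G_nG_{n*})\ln\frac{G_n'G'_{n*}}{G_nG_{n*}}\,d\omega\,dv_* .
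\]

\emph{Step 2: compactness.} All $L^1$ statements below are local in $(t,x)$, and are taken with respect to $Mdv$, $MM_*dvdv_*$ or $d\mu$ in the momenta. The $G_n$ are uniformly integrable, so $G_n\rightharpoonup G$ along a subsequence. Put $\rho_n=\av{G_n}$ and $\rho=\av G$. For every $K>1$,
\begin{equation}\label{ark}
Q_n^-\lesssim G_n\rho_n,\qquad Q_n^+\le KQ_n^-+D_n/\ln K .
\end{equation}
Hence $Q_n^\pm/(1+G_n)$ and $Q_n^\pm/(1+\rho_n)$ are uniformly integrable.

We use the averaging lemma of \cite{GLPS}. It states that if $\av{\one_{\{|\tau+\tv\cdot\xi|\le\delta\}}}\lesssim\delta$ for $\tau^2+|\xi|^2=1$, and if $Y_n$ and $SY_n$ are uniformly integrable, then $\av{\zeta Y_n}$ is relatively compact in $L^1$ for every bounded $\zeta(v)$. The first condition holds by isotropy. Apply the lemma to $Y_n=\beta_\delta(G_n)$, where $\beta_\delta(r)=\delta^{-1}\ln(1+\delta r)$. As $\delta\to0$, $\beta_\delta(G_n)-G_n\to0$ in $L^1$, uniformly in $n$. Thus $\av{\zeta G_n}\to\av{\zeta G}$ strongly. Since $\chi_n\to1$ in measure, $\nu_n(G_n)\to\nu(G)$ strongly as well.

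For fixed $\lambda>0$, the functions $G_nG_{n*}/(1+\lambda\rho_n)$ are uniformly integrable. Testing them against products $\zeta_1(t,x)\zeta_2(v)\zeta_3(v_*)$ identifies their weak limit. We obtain
\[
\frac{\chi_nG_nG_{n*}}{1+\lambda\rho_n}\rightharpoonup\frac{GG_*}{1+\lambda\rho}\quad\text{in }L^1(dt\,dx\,d\mu).
\]
By the symmetry of $\mu$, the same holds for the primed products. In particular,
\[
Q_n^+/(1+\rho_n)\rightharpoonup Q^+(G)/(1+\rho).
\]
The function $(r-s)\ln(r/s)$ is convex and homogeneous of degree one. Lower semicontinuity, followed by $\lambda\to0$, gives \eqref{ent} for almost every $t$.

\emph{Step 3: the equation.} For $\delta=1/k$, extract weak limits $G_\delta$, $J_\delta$ and $Q_\delta$ of $\beta_\delta(G_n)$, $G_n\beta'_\delta(G_n)$ and $\beta_\delta'(G_n)Q_n^+$. Then
\[
SG_\delta=Q_\delta-J_\delta\,\nu(G),\qquad G_\delta(0)=\beta_\delta(F_0/M).
\]
We have $J_\delta\le G_\delta$, and both increase to $G$ as $\delta\downarrow0$. Also $Q_\delta\uparrow Q^+(G)$, because $(1-\beta_\delta'(G_n))Q_n^+/(1+\rho_n)\to0$ in $L^1$, uniformly in $n$. By \eqref{ark},
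\[
Q_\delta\le2J_\delta\,\nu(G)+\bar D/\ln2,
\]
where $\bar D$ is the absolutely continuous part of a weak limit of $D_n$ in the sense of measures.

For $\beta$ as in \eqref{ren}, the chain rule gives $S\beta(G_\delta)=\beta'(G_\delta)(Q_\delta-J_\delta\nu(G))$. The right side is dominated by $C(\nu(G)+\bar D)$. Letting $\delta\to0$ proves \eqref{ren}, with the prescribed initial value.

Each $\beta(G)$ solves a transport equation with a locally integrable source, so it is continuous in time with values in $L^1_{\rm loc}$. By the entropy bound, $\beta_\delta(G)\to G$ in $L^1_{\rm loc}$ uniformly in time, so $G$ is continuous too. Fatou's lemma then extends \eqref{ent} to all $t$.
\end{proof}

\subsection{Convergence to the Navier--Stokes--Fourier system}

\begin{proof}[Proof of Theorem \ref{T2}, except for \eqref{eu}]
\emph{Step 1: the slow modes.} Let $z^0=P_0z$. We have $|\av{X(\phi^0)^2}|\lesssim a^2$ and $|\aav{\check Xq}|\lesssim d$. So Lemma \ref{cons} gives
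\begin{equation}\label{z0}
\partial_tz^0+\eps^{-1}\bA z^0=R_\eps,\qquad\|R_\eps\|_{L^1(I;H^{-3})}\le C|I|^{1/2}+o(1),
\end{equation}
uniformly over intervals $I\subset[0,T]$. Write $P_sz=u_\eps\cdot v+\theta_\eps\psi_0$, where
\[
u_\eps=h^{-1}\mathbb P\av{vz},\qquad\theta_\eps=c_p^{-1}\av{\psi_0z}.
\]
These functions are bounded in $L^\infty_tL^2_x$. Since $P_s\bA=0$, \eqref{z0} makes them asymptotically equicontinuous with values in $H^{-3}$. After a diagonal extraction,
\begin{equation}\label{slow}
(u_\eps,\theta_\eps)\to(u,\theta)\quad\text{in }C([0,T];L^2_x\text{-weak})\ \text{ for every }T .
\end{equation}
We have $\dv u=0$, and \eqref{NS0} follows from \eqref{z} and \eqref{hyp}. Put $g=u\cdot v+\theta\psi_0$, with $\psi_0$ formed with $m_\eps$. Then $\tn{\sqrt Mg-f}\to0$ uniformly in time.

\emph{Step 2: the sound waves.} Here we use dispersion, as in the low Mach number limit \cite{DG}. If $\hat Y$ is supported in $\{|\xi|\le2N\}$, polar coordinates and Plancherel's theorem in $t$ give
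\[
\sup_x\int_\R\big|e^{\pm\ii c_st|D_x|/\eps}Y(x)\big|^2\,dt\lesssim\eps N^2\|Y\|_{L^2_x}^2 .
\]
Apply this estimate in Duhamel's formula for \eqref{z0}. We find that $\Pi_NP_az=O(\sqrt\eps)$ in $L^2_{\rm loc}$ for each fixed $N$.

By \eqref{slow}, the coefficients of $\Pi_NP_sz$ converge pointwise and boundedly to those of $\Pi_Ng$. Combining these two facts with \eqref{z} and Lemmas \ref{trunc} and \ref{xcomp}, we obtain
\[
\|\phi-g\|\to0\quad\text{in }L^2_{\rm loc}([0,\infty)\times\R^3).
\]
This proves the convergence of $f_\eps$. For the moments, note that $(G-1)/\eps=\phi+\eps\phi^2/4$. Splitting at $E=\eps^{-1/2}$ and using \eqref{young} gives $\eps\av{(1+E)\phi^2}\lesssim\eps^{1/2}\eta+\eps$. This completes the proof of (1).

\emph{Step 3: the equations.} Let $Du$ be the symmetric part of $\nabla u$. By Lemma \ref{cons}(3) and \eqref{iso},
\begin{equation}\label{visc}
\aav{\check Aq}\rightharpoonup2\kappa_1Du,\qquad\aav{\check Bq}\rightharpoonup\kappa_0\nabla\theta\qquad\text{weakly in }L^2((0,\infty)\times\R^3).
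\end{equation}
Since $\dv u=0$, it follows that $\nabla u$ and $\nabla\theta$ belong to $L^2((0,\infty)\times\R^3)$.

In \eqref{weak1} take $y=\Psi\cdot v+\Theta\psi_0$, with test functions $\Psi,\Theta$ and $\dv\Psi=0$. Then $\bA y=0$ and $P_1(\tv\cdot\nabla y)=A:\nabla\Psi+B\cdot\nabla\Theta$. The quadratic term converges by Step 2, and its limit is given by \eqref{quad}. We obtain
\begin{align*}
\int(hu\cdot\Psi+c_p\theta\Theta)\,dx\Big|_0^t=\int_0^t\!\!\int\Big(&hu\cdot\partial_t\Psi+(hu\otimes u-2\kappa_1Du):\nabla\Psi\\
&+c_p\theta\,\partial_t\Theta+(c_p\theta u-\kappa_0\nabla\theta)\cdot\nabla\Theta\Big)\,dx\,ds .
\end{align*}
This is the weak form of \eqref{NS}.

\emph{Step 4: proof of \eqref{et}.} We have $u\cdot\nabla\theta\in L^2_tL^1_x$. Mollify the temperature equation in $x$, and multiply it by $j_K'$ of the mollified temperature, where $j_K(r)=K^2\ln\cosh(r/K)$. Since $j_K'$ and $j_K''$ are bounded and continuous, the mollification can be removed. The convection term becomes $\int u\cdot\nabla j_K(\theta)\,dx=0$. Thus
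\[
c_p\int j_K(\theta)\,dx\Big|_0^t+\kappa_0\int_0^t\!\!\int j_K''(\theta)|\nabla\theta|^2\,dx\,ds=0 .
\]
Letting $K\to\infty$ gives \eqref{et}. The same argument, applied to a difference of two solutions, shows that $u$ and $\theta(0)$ determine $\theta$.
\end{proof}

\subsection{Energy inequality and structure of the initial layer}

We keep the subsequence just constructed. Define
\begin{gather*}
\cE(t)=\tfrac12\tn{f(t)}^2=\tfrac12\int(h|u|^2+c_p\theta^2)(t)\,dx,\\
\cG(t)=H_0-\tfrac12\tn{f_0}^2+\cE(0)-\cE(t)-\int_0^t\!\!\int(\kappa_1|\nabla u|^2+\kappa_0|\nabla\theta|^2)\,dx\,ds .
\end{gather*}
By \eqref{et}, inequality \eqref{eu} is equivalent to $\cG(t)\ge0$.

We need dual lower bounds for the entropy production and for the entropy. The symmetries of $\mu$ give $\aav{q[\zeta]}=-4\aav{\zeta q}$. Expanding $\aav{(q+[\zeta])^2}\ge0$, we obtain
\begin{equation}\label{dual}
\tfrac14d^2\ge2\aav{\zeta q}-\cD(\zeta,\zeta)\qquad\text{for all }\zeta\in L^2(wMdv).
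\end{equation}

\begin{lem}\label{low}
Suppose that $\tn{Z_\eps}\lesssim1$ and $\tn{Z_\eps\one_{\{|Z_\eps|>\eps^{-1/2}\}}}\to0$. Then, for any times $t_\eps$,
\[
\cH_\eps(t_\eps)\ge(\phi(t_\eps),Z_\eps)-\tfrac12\tn{Z_\eps}^2+\tfrac14\tn{\phi(t_\eps)-Z_\eps}^2+o(1).
\]
\end{lem}
\begin{proof}
We may replace $Z_\eps$ by $\zeta=Z_\eps\one_{\{|Z_\eps|\le\eps^{-1/2}\}}$. We have
\[
\Phi(G)-\eps\zeta(G-1)+(e^{\eps\zeta}-1-\eps\zeta)=e^{\eps\zeta}\Phi(Ge^{-\eps\zeta})\ge(\sqrt G-e^{\eps\zeta/2})^2 .
\]
Divide by $\eps^2$ and integrate. The lemma follows from \eqref{ap}, the identity $G-1=\eps\phi+\eps^2\phi^2/4$, and the bound $|\eps\zeta|\le\eps^{1/2}$.
\end{proof}

\begin{lem}\label{kin}
If $s_\eps\to s<\infty$, then $f_\eps(\eps^2s_\eps)\rightharpoonup e^{sL}f_0$ weakly in $L^2(\R^6)$, and
\[
\liminf_{\eps\to0}\frac14\int_0^{\eps^2s_\eps}\!\!\!\int d^2\,dx\,dt\ge\frac12\tn{f_0}^2-\frac12\tn{e^{sL}f_0}^2 .
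\]
\end{lem}
\begin{proof}
We work in the fast time $\varsigma=t/\eps^2$, on a bounded interval. By \eqref{ap} and Lemma \ref{relax}, $\eps d$ and $b$ are bounded in $L^2(d\varsigma\,dx)$. For bounded $\zeta$, \eqref{qid} and \eqref{form} give
\begin{equation}\label{fast}
\eps\aav{\zeta q}=-\cD(\zeta,\phi)+O(\eps a^2).
\end{equation}
Let $\zeta\in C_c^\infty(\R^6)$. Multiply the second relation of \eqref{Sz} by $\eps$, integrate, and use \eqref{fast} and \eqref{z}. This yields, uniformly in $\varsigma$,
\[
(\zeta,\phi)\Big|_0^\varsigma=-\int_0^\varsigma\!\!\int\cD(\zeta,\phi)\,dx\,d\varsigma'+o(1).
\]
The functions $\sqrt{\nu M}\phi$ are bounded in $L^2(d\varsigma\,dx\,dv)$. Write any weak limit as $\sqrt{\nu M}\bar\phi$, with $m=m_0$. By Lemma \ref{comp} we can pass to the limit in the last identity. We find that $\bar\phi$ is the variational solution of $\partial_\varsigma\bar\phi=L\bar\phi$ with $\sqrt M\bar\phi(0)=f_0$. This solution is unique, so $\sqrt M\bar\phi=e^{\varsigma L}f_0$. The first assertion follows.

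Next apply \eqref{dual} to $-\zeta/\eps$, with $\zeta\in C_c^\infty((0,s)\times\R^6)$, and use \eqref{fast}. The lower limit in the statement is at least
\[
\int_0^s\!\!\int\big(2\cD(\zeta,\bar\phi)-\cD(\zeta,\zeta)\big)\,dx\,d\varsigma .
\]
Let $\zeta\to\bar\phi$, and use the energy identity for $\bar\phi$.
\end{proof}

The next estimate contains both \eqref{eu} and \eqref{layer}.

\begin{lem}\label{main}
If $t_\eps\to t<\infty$, then
\[
\limsup_{\eps\to0}\tn{f_\eps(t_\eps)-f(t)-f_\eps^{osc}(t_\eps)-e^{t_\eps L/\eps^2}P_1f_0}^2\le4\,\cG(t).
\]
\end{lem}
\begin{proof}
Passing to subsequences, we may assume that $t_\eps/\eps^2\to s\in[0,\infty]$.

\emph{Case $s<\infty$.} Then $t=0$ and $t_\eps/\eps\to0$. The sum of the three subtracted terms therefore converges strongly to
\[
P_sf_0+P_af_0+e^{sL}P_1f_0=e^{sL}f_0 .
\]
Apply Lemma \ref{low} with $\sqrt MZ_\eps=e^{sL}f_0$, and use both parts of Lemma \ref{kin}. We get
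\[
\tfrac12\tn{e^{sL}f_0}^2+\tfrac14\tn{f_\eps(t_\eps)-e^{sL}f_0}^2\le H_0-\tfrac12\tn{f_0}^2+\tfrac12\tn{e^{sL}f_0}^2+o(1).
\]
This is the claim, since $\cG(0)=H_0-\frac12\tn{f_0}^2$.

\emph{Case $s=\infty$.} The term $e^{t_\eps L/\eps^2}P_1f_0$ now tends to $0$. Given $\delta\in(0,1)$, choose $f_0^\delta$ with $\tn{f_0-f_0^\delta}\le\delta$. We take it to be a finite sum of products of a function of $v$ and a function of $x$ whose Fourier transform lies in $C_c^\infty(\R^3\setminus0)$. Let $y$ be the field of Lemma \ref{wave} with $\sqrt My_0=P_af_0^\delta$, where $m=m_\eps$. Then
\begin{equation}\label{yosc}
\sup_{t'\le T}\tn{\sqrt My(t')-f_\eps^{osc}(t')}\le\delta+o(1),\qquad\int_0^T\|\nabla y\|_{L^\infty_x}\,dt'\to0 .
\end{equation}

Insert $y$ in \eqref{weak1}. The quadratic term tends to $0$ by \eqref{ap} and \eqref{yosc}. The first term on the right is $-\int(\bB y,z)$, which we evaluate by \eqref{weak2} and \eqref{z}. By \eqref{z} again, $z$ may be replaced by $\phi$ on the left. We obtain
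\[
(y,\phi)\Big|_0^{t_\eps}=-2\int_0^{t_\eps}\!\!\!\int\aav{\check yq}+o(1).
\]
The equation for $y$ gives $\frac12\tn y^2\big|_0^{t_\eps}=-\int_0^{t_\eps}\!\int\cD(\check y,\check y)$. Put $J_\eps=(y,\phi)-\frac12\tn y^2$. Then
\begin{equation}\label{J}
\int_0^{t_\eps}\!\!\!\int\big(2\aav{\check yq}-\cD(\check y,\check y)\big)=J_\eps(0)-J_\eps(t_\eps)+o(1).
\end{equation}
Moreover,
\[
\lim_{\eps\to0}J_\eps(0)=\tfrac12\tn{P_af_0}^2-\tfrac12\tn{P_a(f_0-f_0^\delta)}^2\ge\tfrac12\tn{P_af_0}^2-\tfrac12\delta^2 .
\]

Now let $U$ be a symmetric traceless matrix field and $V$ a vector field, both in $C_c^\infty((0,t)\times\R^3)$. If $t=0$, take $U=V=0$. Put $\zeta=U:\check A+V\cdot\check B$. By \eqref{visc} and \eqref{iso},
\[
\iint\big(2\aav{\zeta q}-\cD(\zeta,\zeta)\big)\to\iint\big(4\kappa_1U:Du-2\kappa_1|U|^2+2\kappa_0V\cdot\nabla\theta-\kappa_0|V|^2\big).
\]
The supremum of the right side over $U$ and $V$ is $\int_0^t\!\int(\kappa_1|\nabla u|^2+\kappa_0|\nabla\theta|^2)$. By \eqref{yosc}, the cross term $\iint\cD(\zeta,\check y)$ tends to $0$.

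Fix $s_1<\infty$. On $[0,\eps^2s_1]$ we bound $\frac14\iint d^2$ from below by Lemma \ref{kin}. On $[\eps^2s_1,t_\eps]$ we use \eqref{dual} with the test function $\zeta+\check y$. The interval $[0,\eps^2s_1]$ contributes only $O(\eps)$ to the integral in \eqref{J}. After letting $\eps\to0$, we take the supremum over $U$ and $V$ and let $s_1\to\infty$. This gives
\[
\limsup_{\eps\to0}\big(\cH_\eps(t_\eps)-J_\eps(t_\eps)\big)\le H_0-\tfrac12\tn{P_1f_0}^2-\tfrac12\tn{P_af_0}^2-\int_0^t\!\!\int(\kappa_1|\nabla u|^2+\kappa_0|\nabla\theta|^2)+\tfrac12\delta^2 .
\]
Since $\tn{f_0}^2=2\cE(0)+\tn{P_af_0}^2+\tn{P_1f_0}^2$, this reads
\begin{equation}\label{up}
\limsup_{\eps\to0}\big(\cH_\eps(t_\eps)-J_\eps(t_\eps)\big)\le\cG(t)+\cE(t)+\tfrac12\delta^2 .
\end{equation}

Finally, apply Lemma \ref{low} with $Z_\eps=g(t)+y(t_\eps)$. Its hypothesis holds because the coefficients of $g(t)$ are fixed functions in $L^2_x$, and those of $y$ are bounded in $L^2_x\cap L^\infty_x$. By \eqref{slow} and \eqref{z}, $(\phi(t_\eps),g(t))\to2\cE(t)$. By Lemma \ref{wave}, $(g(t),y(t_\eps))\to0$, since $P_sP_a=0$. Hence
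\[
\cH_\eps(t_\eps)-J_\eps(t_\eps)\ge\cE(t)+\tfrac14\tn{\phi(t_\eps)-g(t)-y(t_\eps)}^2+o(1).
\]
Compare this with \eqref{up}, use \eqref{yosc}, and let $\delta\to0$.
\end{proof}

Lemma \ref{main} implies $\cG(t)\ge0$ for every $t$. This proves \eqref{eu} and completes the proof of Theorem \ref{T2}.

\begin{proof}[Proof of Theorem \ref{T3}]
By hypothesis and \eqref{et}, $\cG(t)=0$ for all finite $t\le T$. So $\cE$ is continuous, and $f$ is strongly continuous with values in $L^2(\R^6)$. If $T<\infty$, \eqref{layer} follows from Lemma \ref{main}, since every sequence of times in $[0,T]$ has a convergent subsequence.

Let $T=\infty$. We first check that $\cE(t)\to0$. Duhamel's formula for \eqref{NS} and the bound on $\cE$ give, for some $c>0$,
\[
|(\hat u,\hat\theta)(t,\xi)|\le e^{-c|\xi|^2t}|(\hat u,\hat\theta)(0,\xi)|+C|\xi|^{-1}.
\]
Splitting the frequencies at $|\xi|=\lambda$, we get
\[
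\cE(t)\lesssim o(1)+\lambda+\lambda^{-2}\|\nabla(u,\theta)(t)\|_{L^2_x}^2\qquad\text{as }t\to\infty .
\]
The energy is nonincreasing, and the last norm is integrable in time. So $\cE(t)\to0$.

Now fix $T_1<\infty$. For $t\ge T_1$, \eqref{ap} gives $\tn{f_\eps(t)}^2\le4\cH_\eps(T_1)$. Use \eqref{up} and \eqref{yosc} with $t_\eps=T_1$, and let $\delta\to0$. This gives
\[
\limsup_{\eps\to0}\cH_\eps(T_1)\le\cE(T_1)+C\tn{e^{cT_1\Delta}f_0}.
\]
The right side tends to $0$ as $T_1\to\infty$. The other three terms in \eqref{layer} are also uniformly small for $t\ge T_1$ when $T_1$ is large. Together with the convergence on $[0,T_1]$, this proves \eqref{layer}.

For the last assertion we use the Prodi--Serrin theorem \cite[Chapter V]{Sohr}. A Leray--Hopf solution in the stated class satisfies the energy equality, and it coincides with every Leray--Hopf solution having the same datum. By Theorem \ref{T2}, every subsequential limit $u$ is therefore this solution. It determines $\theta$, by Step 4 above. Hence the whole sequence converges.
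\end{proof}

\section{Appendix}

\subsection{Moments of the equilibrium}

\begin{lem}\label{mom}
For all $m\in[0,1]$,
\[
|v|-1\le E\le\max(|v|,\tfrac12|v|^2),\qquad\min(1,|v|)\le|\tv|\lesssim\min\big(1+|v|,\sqrt{1+E}\big).
\]
The quantities $Z^{\pm1}$, $\av{|\tv|^{-1}}$ and $\av{(1+E)^ke^{E/2}}$ are bounded uniformly in $m$, and $h$ and $c_v$ are positive and continuous in $m$. For every polynomial $j$,
\begin{equation}\label{ibp}
\av{j(E)\,v_i\tv_k}=\delta_{ik}\av{(j+j'+j''+\cdots)(E)} .
\end{equation}
The components of $A$ and $B$ are orthogonal to $N_0$, and
\begin{equation}\label{iso}
\av{\check A_{ij}A_{kl}}=\kappa_1\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad\av{\check B_iB_j}=\kappa_0\delta_{ij},\qquad\av{\check A_{ij}B_k}=0 .
\end{equation}
For $g=u\cdot v+\theta\psi_0$,
\begin{equation}\label{quad}
\tfrac12\av{Ag^2}=h\big(u\otimes u-\tfrac13|u|^2I\big),\qquad\tfrac12\av{Bg^2}=c_p\,\theta u .
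\end{equation}
\end{lem}
\begin{proof}
We have $\gamma=m+(1-m)E$ and $|v|^2=2mE+(1-m)E^2$. The second identity gives the bounds on $E$. The bounds on $\tv$ follow from
\[
\tfrac34\min(1,|v|^2)\le\gamma^2\le\max(1,|v|^2),\qquad|\tv|^2\le2E/\gamma .
\]
The uniform bounds and the continuity in $m$ then follow by dominated convergence.

Since $\tv M=-\nabla_vM$, an integration by parts gives
\[
\av{j(E)v_i\tv_k}=\delta_{ik}\av{j(E)}+\av{j'(E)v_i\tv_k}.
\]
Iterating this proves \eqref{ibp}. In particular,
\[
\av{\psi_0v_1\tv_1}=0,\qquad\av{\psi_0^2v_1\tv_1}=c_p,\qquad\av{v_1^2}=\av{\gamma v_1\tv_1}=m+(1-m)(\bar E+1).
\]
In the same way, $\av{A_{12}v_1v_2}=\av{v_1^2v_2\tv_2}=h$. The remaining statements follow from the invariance of $M$ and $L$ under the orthogonal group.
\end{proof}

\subsection{The collision frequency and the operator $K_m$}\label{s52}

We recall the centre-of-momentum formulas \cite{CK,Strain}, written in our units. The cases $m=0$ and $m=1$ follow by continuity. Put
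\[
V=v+v_*,\qquad\ell^2=4m(E+E_*)+(1-m)(E+E_*)^2-|V|^2,\qquad\gamma_c^2=m^2+\tfrac14(1-m)\ell^2 .
\]
Then $v_M=\ell\gamma_c/(2\gamma\gamma_*)$, $v'_*=V-v'$, and
\begin{equation}\label{cm}
v'=\frac V2+\frac\ell2\Big(\omega+\frac{(1-m)(V\cdot\omega)V}{2\gamma_c(\gamma+\gamma_*+2\gamma_c)}\Big),\qquad E'=\frac{E+E_*}2+\frac{\ell\,V\cdot\omega}{4\gamma_c}.
\end{equation}
As $\omega$ varies, $(v',v'_*)$ runs over all pairs with the given total momentum and energy. In invariant form,
\begin{equation}\label{inv}
d\mu=\frac{2\gamma_c^2MM_*}{\gamma\gamma_*\gamma'\gamma'_*}\,\delta(v+v_*-v'-v'_*)\,\delta(E+E_*-E'-E'_*)\,dv\,dv_*\,dv'\,dv'_* .
\end{equation}

\begin{lem}\label{nu}
We have $v_M\le\frac12(|\tv|+|\tv_*|)$, and $w\lesssim\nu\lesssim w$.
\end{lem}
\begin{proof}
The upper bounds follow from \eqref{Q}. Since $(1-m)|\tv|^2\le1$, we have
\[
(1-m)|\tv\times\tv_*|^2\le\min(|\tv|^2,|\tv_*|^2).
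\]
So $v_M\ge\frac12\max(|\tv|,|\tv_*|)$ when $v\cdot v_*\le0$. Integrating over $\{v\cdot v_*\le0,\ |v_*|\ge1\}$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{comp}]
The term $\aav{\zeta\phi_*}$ in \eqref{form} corresponds to the kernel $4\pi v_M(MM_*/\nu\nu_*)^{1/2}$. By dominated convergence, this kernel is continuous in $m$ with values in $L^2(\R^6)$. It remains to treat $\aav{\zeta\phi'}$.

For a function $0\le\chi\le1$ of $(m,v,v_*,v')$, let $K[\chi]$ be the operator on $L^2(dv)$ associated with $\aav{\chi\zeta\phi'}$. We must show that $K[1]$ is compact and norm continuous. The norm of $K[\chi]$ is monotone and subadditive in $\chi$. Let $\mathbf P_v$ be the probability measure $v_MM_*\,d\omega\,dv_*/\nu(v)$, with expectation $\mathbf E_v$. Let $\chi^\dagger$ be obtained from $\chi$ by exchanging $(v,v_*)$ and $(v',v'_*)$. The Cauchy--Schwarz inequality and the symmetry of $\mu$ give
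\begin{equation}\label{schur}
\|K[\chi]\|^2\le\min\Big(\sup_{v\ne0}\mathbf E_v\chi,\ \sup_{v\ne0}\mathbf E_v\chi^\dagger\Big).
\end{equation}

Two facts hold under $\mathbf P_v$, uniformly in $m$ and $v\neq0$.

(a) By Lemma \ref{nu}, $v_*$ has density at most $Cw_*M_*$. Hence $\mathbf P_v(E_*>R)\lesssim e^{-R/2}$. Also $\mathbf P_v(|E_*-E|\le\delta)\lesssim\sqrt\delta$ for $\delta\le1$, because $|v|$ is a concave function of $E$ that is $O(\sqrt E)$ near $0$.

(b) By \eqref{cm}, conditionally on $v_*$, the energy $E'$ is uniformly distributed on an interval. This interval contains $E$ and $E_*$, and it is contained in $[0,E+E_*]$.

For large $R$, set
\[
\chi_1=\one_{\{E>R^2,\ E'\ge E-R\}},\qquad\chi_2=\one_{\{E'<E-R\}},\qquad\chi_3=\one_{\{E<R^{-2}\}} .
\]
By (a) and (b),
\begin{align*}
\mathbf E_v\chi_1&\le\mathbf P_v(E_*>R)+\frac{2R}{R^2-R},\\
\mathbf E_v\chi_2^\dagger&\le\mathbf P_v(E_*>R),\\
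\mathbf E_v\chi_3^\dagger&\le\mathbf P_v(|E_*-E|\le R^{-1})+R^{-1}.
\end{align*}
Therefore, by \eqref{schur},
\begin{equation}\label{tails}
\sup_m\big\|K[\one_{\{E\notin[R^{-2},R^2]\}}]\big\|\to0\qquad\text{as }R\to\infty .
\end{equation}

Let $\mathcal O\subset[0,1]\times\R^9$ be the relatively open set of those $(m,v,v_*,v')$ for which $v$, $v_*$, $v'$ and $v'_*=v+v_*-v'$ are nonzero and $\tv_*\ne\tv'_*$. For fixed $m$ and $v\ne0$, its complement is $\mathbf P_v$-null. Indeed, when $\ell>0$ the map $\omega\mapsto v'_*$ parametrizes an ellipsoid injectively. The equality $\tv'_*=\tv_*$ forces $v'_*$ onto the ray through $v_*$, which meets this ellipsoid in at most two points.

Choose $\vartheta_n\in C_c(\mathcal O)$ with $0\le\vartheta_n\uparrow\one_{\mathcal O}$. On the compact set $\{(m,v):R^{-2}\le E\le R^2\}$, the continuous functions $\mathbf E_v(1-\vartheta_n)$ decrease to $0$. By Dini's theorem they converge uniformly. Together with \eqref{schur} and \eqref{tails}, this gives
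\[
\sup_m\|K[1]-K[\vartheta_n]\|\to0 .
\]

Finally, by \eqref{inv}, the operator $K[\vartheta_n]$ has the kernel
\[
\frac1{\sqrt{\nu M\nu'M'}}\int\vartheta_n\,\frac{2\gamma_c^2MM_*}{\gamma\gamma_*\gamma'\gamma'_*}\,\delta\big(E+E(v_*)-E'-E(v+v_*-v')\big)\,dv_* .
\]
On the support of $\vartheta_n$, the argument of the delta function is smooth in all variables, and its gradient in $v_*$ is $\tv_*-\tv'_*\ne0$. By the implicit function theorem, the kernel is a continuous, compactly supported function of $(m,v,v')$. So $K[\vartheta_n]$ is Hilbert--Schmidt and norm continuous in $m$. Its uniform limit $K[1]$ is therefore compact and norm continuous.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Ars} D. Ars\'enio, From Boltzmann's equation to the incompressible Navier--Stokes--Fourier system with long-range interactions, Arch. Ration. Mech. Anal. 206 (2012), 367--488.

\bibitem{BGL} C. Bardos, F. Golse, C. D. Levermore, Fluid dynamic limits of kinetic equations II: convergence proofs for the Boltzmann equation, Comm. Pure Appl. Math. 46 (1993), 667--753.

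\bibitem{BU} C. Bardos, S. Ukai, The classical incompressible Navier--Stokes limit of the Boltzmann equation, Math. Models Methods Appl. Sci. 1 (1991), 235--257.

\bibitem{BGS} T. Bodineau, I. Gallagher, L. Saint-Raymond, From hard sphere dynamics to the Stokes--Fourier equations: an $L^2$ analysis of the Boltzmann--Grad limit, arXiv:1511.03057.

\bibitem{COWX} C. Cao, J. Ouyang, Y. Wang, C. Xiao, The global well-posedness and Newtonian limit for the relativistic Boltzmann equation in a periodic box, arXiv:2401.17634.

\bibitem{CGT} K. Carrapatoso, I. Gallagher, I. Tristani, The Navier--Stokes limit of kinetic equations for low regularity data, arXiv:2503.12046.

\bibitem{CK} C. Cercignani, G. M. Kremer, The Relativistic Boltzmann Equation: Theory and Applications, Birkh\"auser, 2002.

\bibitem{DG} B. Desjardins, E. Grenier, Low Mach number limit of viscous compressible flows in the whole space, Proc. R. Soc. Lond. A 455 (1999), 2271--2279.

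\bibitem{DL} R. J. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, Ann. of Math. 130 (1989), 321--366.

\bibitem{DE88} M. Dudy\'nski, M. L. Ekiel-Je\.zewska, On the linearized relativistic Boltzmann equation I, Comm. Math. Phys. 115 (1988), 607--629.

\bibitem{DE92} M. Dudy\'nski, M. L. Ekiel-Je\.zewska, Global existence proof for relativistic Boltzmann equation, J. Stat. Phys. 66 (1992), 991--1001.

\bibitem{GT} I. Gallagher, I. Tristani, On the convergence of smooth solutions from Boltzmann to Navier--Stokes, Ann. H. Lebesgue 3 (2020), 561--614.

\bibitem{GS93} R. T. Glassey, W. A. Strauss, Asymptotic stability of the relativistic Maxwellian, Publ. Res. Inst. Math. Sci. 29 (1993), 301--347.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport equation, J. Funct. Anal. 76 (1988), 110--125.

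\bibitem{GSR02} F. Golse, L. Saint-Raymond, Velocity averaging in $L^1$ for the transport equation, C. R. Math. Acad. Sci. Paris 334 (2002), 557--562.

\bibitem{GSR04} F. Golse, L. Saint-Raymond, The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels, Invent. Math. 155 (2004), 81--161.

\bibitem{GSR09} F. Golse, L. Saint-Raymond, The incompressible Navier--Stokes limit of the Boltzmann equation for hard cutoff potentials, J. Math. Pures Appl. 91 (2009), 508--552; arXiv:0808.0039.

\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, Arch. Ration. Mech. Anal. 197 (2010), 713--809.

\bibitem{JM} N. Jiang, N. Masmoudi, Boundary layers and incompressible Navier--Stokes--Fourier limit of the Boltzmann equation in bounded domain I, Comm. Pure Appl. Math. 70 (2017), 90--171.

\bibitem{Jiang} Z. Jiang, Global existence proof for relativistic Boltzmann equation with hard interactions, J. Stat. Phys. 130 (2008), 535--544.

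\bibitem{LNST} H. Lee, E. Nungesser, J. Stalker, P. Tod, The massless Boltzmann equation in Minkowski spacetime, arXiv:2606.30437.

\bibitem{LeMa} C. D. Levermore, N. Masmoudi, From the Boltzmann equation to an incompressible Navier--Stokes--Fourier system, Arch. Ration. Mech. Anal. 196 (2010), 753--809.

\bibitem{LZ} Y. Li, M. Zhong, Incompressible Navier--Stokes limit of the relativistic Boltzmann equation with the optimal convergence rate, arXiv:2609.22738.

\bibitem{LM40} A. Lichnerowicz, R. Marrot, Propri\'et\'es statistiques des ensembles de particules en relativit\'e restreinte, C. R. Acad. Sci. Paris 210 (1940), 759--761.

\bibitem{Lions} P.-L. Lions, Conditions at infinity for Boltzmann's equation, Comm. Partial Differential Equations 19 (1994), 335--367.

\bibitem{SR09} L. Saint-Raymond, Hydrodynamic limits: some improvements of the relative entropy method, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 705--744.

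\bibitem{Sohr} H. Sohr, The Navier--Stokes Equations: An Elementary Functional Analytic Approach, Birkh\"auser, 2001.

\bibitem{SS} J. Speck, R. M. Strain, Hilbert expansion from the Boltzmann equation to relativistic fluids, Comm. Math. Phys. 304 (2011), 229--280.

\bibitem{Strain} R. M. Strain, Coordinates in the relativistic Boltzmann theory, Kinet. Relat. Models 4 (2011), 345--359.

\bibitem{STV} R. M. Strain, M. Taylor, R. Velozo Ruiz, Future global stability of Maxwell--J\"uttner equilibria and vacuum for the massless Boltzmann equation on FLRW spacetimes, arXiv:2606.00175.

\bibitem{WX} Y. Wang, C. Xiao, Hydrodynamic limit and Newtonian limit from the relativistic Boltzmann equation to the classical Euler equations, arXiv:2308.16646.

\end{thebibliography}

\end{document}
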